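\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{indentfirst}
\usepackage{enumerate}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\newtheorem{corollaryalph}[theoremalph]{Corollary}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem*{Thm}{Theorem}
\newtheorem*{Claim}{Claim}

\def\ZZ{{\mathbb Z}}
\def\cD{{\cal D}} \def\cM{{\cal M}} \def\cP{{\cal P}} \def\cQ{{\cal Q}}
\def\cR{{\cal R}} \def\cU{{\cal U}} \def\cV{{\cal V}}
\def\Leb{\operatorname{Leb}}
\def\Diff{\operatorname{Diff}}
\def\Jac{\operatorname{Jac}}
\def\diam{\operatorname{diam}}
\def\bd{\overline{d}}
\def\bD{\overline{D}}
\def\sfh{\mathsf{h}}

\begin{document}

\title{Bernoulli SRB measures for $\mathcal C^1$ generic diffeomorphisms via the variational approach}
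\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, for a $\mathcal C^1$ generic diffeomorphism, every ergodic hyperbolic Sinai-Ruelle-Bowen measure with a dominated splitting is Bernoulli up to a period. This applies to mostly expanding attractors. It also shows that a $\mathcal C^1$ generic volume-preserving diffeomorphism with positive entropy is Bernoulli, which answers a question of Avila, Crovisier and Wilkinson. In the same generality we prove a finiteness theorem for SRB measures, and we approximate them in Ornstein's distance by SRB measures of smooth diffeomorphisms.
\end{abstract}

\section{Introduction}

The measures that Sinai, Ruelle and Bowen built on uniformly hyperbolic attractors \cite{Sin72,BoR75,Rue76} have two striking features. They describe the orbits of Lebesgue typical points. They are also as random as possible: up to a finite period, they are isomorphic to Bernoulli shifts. Pesin theory extends both facts to nonuniformly hyperbolic $\mathcal C^2$ systems. This paper is about the second one in class $\mathcal C^1$, where Pesin theory is not available.

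\smallskip

Let $M$ be a closed connected Riemannian manifold of dimension $d\ge2$. We normalize it to have diameter $1$, and we write $\Leb$ for its volume, rescaled to be a probability. The co-norm of a linear isomorphism $L$ is $m(L)=\|L^{-1}\|^{-1}$. Let $f$ be a $\mathcal C^1$ diffeomorphism and $\Lambda$ a compact invariant set. An invariant splitting $T_\Lambda M=E\oplus F$, with bundles of constant dimension, is \emph{dominated} if for all large $n$
$$\forall x\in\Lambda,\qquad \|Df^n|_{E(x)}\|\le \tfrac12\, m(Df^n|_{F(x)}).$$

We use the variational definition of SRB measures. Let $\mu$ be an ergodic measure with Lyapunov exponents $\lambda_1\ge\dots\ge\lambda_d$. Ruelle's inequality \cite{Rue78} bounds its entropy by the sum of the positive exponents. We call $\mu$ an \emph{SRB measure} when
$$h_\mu(f)=\sum_{\lambda_j>0}\lambda_j>0 .$$
It is \emph{hyperbolic} if no exponent vanishes. It is \emph{dominated hyperbolic} if its support has a dominated splitting $E\oplus F$ with negative exponents along $E$ and positive exponents along $F$. It is \emph{Bernoulli up to a period} if there are $p\ge1$ and an $f^p$-invariant measure $\mu_0$ such that
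$$\mu=\frac1p\sum_{0\le j<p}f^j_*\mu_0$$
and $(f^p,\mu_0)$ is isomorphic to a Bernoulli shift. In the smooth case the picture is complete.

\begin{Thm}[\cite{Pes77,Led84,LeY85}]
Let $\mu$ be an ergodic hyperbolic SRB measure of a $\mathcal C^2$ diffeomorphism. Then its conditional measures on unstable manifolds are equivalent to the leaf volumes, its basin has positive Lebesgue measure, and it is Bernoulli up to a period.
\end{Thm}

The proof rests on bounded distortion and on the absolute continuity of the stable lamination. Both break down in class $\mathcal C^1$, even for uniformly hyperbolic systems \cite{RoY80,Qua96,DGT26}. SRB measures nevertheless exist in this class. Burguet and Yang extended to it the existence theorem of Alves, Bonatti and Viana \cite{ABV00}. Recall that $\Lambda=\bigcap_{n\ge0}f^nU$ is an \emph{attractor} if $U$ is open and $f(\overline U)\subset U$. Given a dominated splitting on $\Lambda$, extend $F$ continuously and set
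$$\overline m_F(x)=\limsup_{n\to\infty}\frac1n\sum_{j=0}^{n-1}\log m(Df|_{F(f^jx)}).$$

\begin{Thm}[{\cite[Theorem A]{BuY23}}]
Let $\Lambda=\bigcap_{n\ge0}f^nU$ be an attractor of a $\mathcal C^1$ diffeomorphism, with a dominated splitting $E\oplus F$. If $\overline m_F>0$ on a subset of $U$ with positive Lebesgue measure, then $\Lambda$ carries an ergodic measure $\mu$ whose exponents along $F$ are positive and such that $h_\mu(f)\ge\int\log\Jac(Df|_F)\,d\mu$.
\end{Thm}

Such an entropic construction says nothing about the mixing properties of the measure. One may hope to recover them for \emph{generic} diffeomorphisms, that is, on a dense $G_\delta$ set. Generic uniqueness of physical measures is known in several classes \cite{CaQ01,Qiu11,CYZ20,Yan19}. In the space $\Diff^1_{\Leb}(M)$ of volume-preserving diffeomorphisms one has the following theorem, which builds on \cite{AvB12}.

\begin{Thm}[{\cite[Theorem B, Corollaries 1 and 2]{ACW16}}]
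A generic $f\in\Diff^1_{\Leb}(M)$ has positive metric entropy if and only if $TM$ has a nontrivial dominated splitting. In this case $\Leb$ is ergodic, weakly mixing and dominated hyperbolic.
\end{Thm}

Avila, Crovisier and Wilkinson ask whether these diffeomorphisms are Bernoulli, or at least mixing \cite[Question 3]{ACW16}. They point out that generic mixing is open even among Anosov diffeomorphisms. The obstacle is that the usual Baire argument, which works for ergodicity and weak mixing, does not apply to mixing: among all measure-preserving transformations, the mixing ones form a meagre set.

\smallskip

We now state our results. Throughout, $\cD$ is a closed subset of $\Diff^1(M)$ in which $\mathcal C^\infty$ diffeomorphisms are dense. The two main examples are $\Diff^1(M)$ itself and, by Avila's theorem \cite{Avi10}, $\Diff^1_{\Leb}(M)$.

\begin{theoremalph}\label{Thm:Bernoulli}
For a generic $f\in\cD$, every ergodic dominated hyperbolic SRB measure is Bernoulli up to a period.
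\end{theoremalph}

The measure is not assumed to lie on an attractor, and no bundle is assumed to be uniformly hyperbolic. The theorem applies in particular to the measures of \cite{BuY23}.

\begin{corollaryalph}\label{Cor:mostly}
Let $f\in\Diff^1(M)$ be generic, and let $\Lambda=\bigcap_{n\ge0}f^nU$ be an attractor with a dominated splitting $E\oplus F$, where $E$ is uniformly contracted or one-dimensional. If $\overline m_F>0$ on a subset of $U$ with positive Lebesgue measure, then $\Lambda$ carries an SRB measure which is Bernoulli up to a period.
\end{corollaryalph}

In the conservative case it answers the question above.

\begin{corollaryalph}\label{Cor:conservative}
For a generic $f\in\Diff^1_{\Leb}(M)$, the following are equivalent:
\begin{enumerate}[i.]
\item $h_{\Leb}(f)>0$,
\item $TM$ has a nontrivial dominated splitting,
\item $(f,\Leb)$ is isomorphic to a Bernoulli shift.
\end{enumerate}
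\end{corollaryalph}

So a generic volume-preserving diffeomorphism with positive entropy is mixing of all orders, and its entropy determines it up to measurable isomorphism.

\smallskip

The finiteness theorem \cite[Theorem D]{BuY23} was proved for $\mathcal C^{1+\alpha}$ diffeomorphisms. It also holds $\mathcal C^1$ generically.

\begin{theoremalph}\label{Thm:finite}
A generic $f\in\cD$ has at most countably many ergodic dominated hyperbolic SRB measures. Moreover, given a compact invariant set $\Lambda$ with a dominated splitting $E\oplus F$ and a number $a>0$, only finitely many ergodic SRB measures on $\Lambda$ satisfy
$$\int\log m(Df|_F)\,d\mu>a\quad\text{and}\quad\int\log\|Df|_E\|\,d\mu<-a .$$
\end{theoremalph}

These results come from a strong approximation property. For invariant measures $\mu$ of $f$ and $\nu$ of $g$, put
$$\bD\big((f,\mu),(g,\nu)\big)=\inf_{\kappa}\int d(x,y)\,d\kappa(x,y),$$
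where $\kappa$ ranges over the $f\times g$-invariant probabilities with marginals $\mu$ and $\nu$. This is a version of Ornstein's distance. It is small when typical orbits of the two systems can be paired so as to stay close for most of the time, forever.

\begin{theoremalph}\label{Thm:approx}
\begin{enumerate}
\item For a generic $f\in\cD$, there are $\mathcal C^\infty$ diffeomorphisms $g_j\in\cD$ converging to $f$ with the following property. For every ergodic dominated hyperbolic SRB measure $\mu$ of $f$, there are ergodic hyperbolic SRB measures $\nu_j$ of $g_j$, for $j$ large, such that $\bD((f,\mu),(g_j,\nu_j))\to0$.
\item For a generic $f\in\Diff^1_{\Leb}(M)$ with positive entropy, $\bD((f,\Leb),(g,\Leb))$ tends to $0$ as $g\to f$ in $\Diff^1_{\Leb}(M)$.
\end{enumerate}
\end{theoremalph}

The proof uses Ornstein's theorem that a process close to a Bernoulli process in distribution and in entropy is close to it in the distance $\bd$. Ornstein and Weiss drew stability results for hyperbolic systems from this fact \cite{OrW91}. Coelho and Quas used $\bd$-continuity to obtain the Bernoulli property for $g$-measures \cite{CoQ98}. The idea of transferring properties of nearby smooth maps to generic $\mathcal C^1$ maps is borrowed from \cite{AvB12}. The new point is to make these ideas work when the smooth approximation is only understood on part of the measure. We do this by localizing the entropy formula between Pliss times, in the spirit of the F\o lner constructions of \cite{Bur24,BuY23}.

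We do not prove that the measures of Theorem \ref{Thm:Bernoulli} are physical for $f$ in the dissipative case. We also say nothing about measures without domination, or about the conservative case with zero entropy.

\section{Localization of the entropy formula}

We will compare a $\mathcal C^1$ diffeomorphism $f$ with a nearby smooth diffeomorphism $g$. A typical orbit of an SRB measure of $f$ splits into excursions from a Pliss block. The short excursions are close to orbits of $g$. About the long ones we know nothing, except that they take up a small fraction $\eta$ of the time.

This fraction is fixed before $g$ is chosen, while the entropy defect tolerated by Ornstein's theorem depends on $g$. So we cannot afford to lose an amount of entropy of order $\eta$. In this section we show that the entropy formula holds on the short excursions alone, with no loss.

We write $S_n\varphi=\sum_{0\le j<n}\varphi\circ f^j$ and $\sfh(t)=-t\log t-(1-t)\log(1-t)$. We will often use the following remark. The ergodic components for $f^q$ of an ergodic measure $\mu$ are permuted cyclically by $f$. Their entropy and exponents are those of $\mu$ multiplied by $q$. Hence they are SRB measures of $f^q$ if and only if $\mu$ is an SRB measure of $f$.

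\subsection{Pliss blocks}

Fix $1\le i\le d-1$. Let $\Lambda^i(f)$ be the set of points whose orbit carries an invariant splitting $E\oplus F$ with $\dim F=i$ such that, at every point $x$ of the orbit,
\begin{equation}\label{e.dom}
\|Df|_{E(x)}\|\le\tfrac12\,m(Df|_{F(x)}).
\end{equation}
The next lemma is classical. Its proof is recalled in the appendix.

\begin{Lemma}\label{Lem:domination}
The splitting at a point of $\Lambda^i(f)$ is unique, and its angle is bounded from below in terms of $\|Df^{\pm1}\|_\infty$. If $f_k\to g$ in $\Diff^1(M)$, $x_k\in\Lambda^i(f_k)$ and $x_k\to x$, then $x\in\Lambda^i(g)$ and the splittings converge.
\end{Lemma}

So $\Lambda^i(f)$ is compact, and $\psi_f:=\log\Jac(Df|_F)$ is continuous on it. Moreover, if $\psi$ is a continuous extension of $\psi_g$ to $M$, then
\begin{equation}\label{e.psi}
\sup_{\Lambda^i(f)}|\psi_f-\psi|\longrightarrow0\quad\text{as }f\to g .
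\end{equation}

The \emph{Pliss block} $\Gamma^i(f)$ is the set of $x\in\Lambda^i(f)$ such that, for all $n\ge1$,
$$\prod_{j=0}^{n-1}\|Df|_{E(f^jx)}\|\le\Big(\frac34\Big)^n\quad\text{and}\quad\prod_{j=0}^{n-1}\|Df^{-1}|_{F(f^{-j}x)}\|\le\Big(\frac34\Big)^n .$$
We say that a measure \emph{charges} a set if it gives it positive measure. The following three properties are immediate.
\begin{itemize}
\item The set of pairs $(f,x)$ with $x\in\Gamma^i(f)$ is closed.
\item $\Gamma^i(f)\subset\Gamma^i(f^q)$ for all $q\ge1$.
\item An ergodic measure $\mu$ that charges $\Gamma^i(f)$ is dominated hyperbolic, and the sum of its positive exponents is $\int\psi_f\,d\mu$.
\end{itemize}

The next statement is a variant of the lemma on bi-Pliss times in \cite{BuY23}.

\begin{Lemma}\label{Lem:biPliss}
Let $\mu$ be an ergodic measure on $\Lambda^i(f)$ such that $\int\log\|Df|_E\|\,d\mu$ and $\int\log\|Df^{-1}|_F\|\,d\mu$ are less than $\log\frac34$. Then $\mu$ charges $\Gamma^i(f)$.
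\end{Lemma}

\begin{proof}
Take a typical point $x$. Define $\alpha,\beta:\ZZ\to\mathbb R$ by $\alpha(0)=\beta(0)=0$ and
\begin{align*}
\alpha(t+1)-\alpha(t)&=\log\|Df|_{E(f^tx)}\|-\log\tfrac34,\\
\beta(t+1)-\beta(t)&=\log\|Df^{-1}|_{F(f^{t+1}x)}\|-\log\tfrac34 .
\end{align*}
Then $f^tx\in\Gamma^i(f)$ if and only if $\alpha(s)\le\alpha(t)$ for all $s\ge t$ and $\beta(s)\ge\beta(t)$ for all $s\le t$. By \eqref{e.dom} and $\frac12\le(\frac34)^2$, the function $\alpha+\beta$ is nonincreasing. By Birkhoff's theorem, $\alpha(s)\to-\infty$ as $s\to+\infty$ and $\beta(s)\to+\infty$ as $s\to-\infty$.

Let $t_1$ maximize $\alpha$ on $[0,+\infty)$, and let $t$ minimize $\beta$ on $(-\infty,t_1]$. For $t\le s\le t_1$ we have $\alpha(s)-\alpha(t)\le\beta(t)-\beta(s)\le0$. For $s\ge t_1$ we have $\alpha(s)\le\alpha(t_1)\le\alpha(t)$. Hence $f^tx\in\Gamma^i(f)$. Almost every orbit meets the block, so the block has positive measure.
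\end{proof}

\begin{Lemma}\label{Lem:power}
Let $\mu$ be an ergodic dominated hyperbolic measure, with $\dim F=i$. For $N$ large, every ergodic component of $\mu$ for $f^N$ charges $\Gamma^i(f^N)$.
\end{Lemma}

\begin{proof}
By Kingman's theorem there is $q$ such that $\varphi=\frac1q\log\|Df^q|_E\|$ has negative integral. Cut an orbit segment of length $N$ into pieces of length $q$ in the $q$ possible ways, and average. This gives $\log\|Df^N|_E\|\le S_N\varphi+C$, with $C$ independent of $N$. If $\mu'$ is an ergodic component for $f^N$, then $\frac1N\sum_{j<N}f^j_*\mu'=\mu$. Hence
$$\int\log\|Df^N|_E\|\,d\mu'\le N\int\varphi\,d\mu+C,$$
which is less than $\log\frac34$ for $N$ large. The same holds for $\|Df^{-N}|_F\|$. For $N$ large the support of $\mu$ also lies in $\Lambda^i(f^N)$, and Lemma \ref{Lem:biPliss} applies.
\end{proof}

\subsection{Dynamical balls at Pliss times}

Put $d_n(x,y)=\max_{0\le j<n}d(f^jx,f^jy)$, and let $B_n(x,r)$ be the open ball for this distance.

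\begin{Lemma}\label{Lem:balls}
Let $g\in\Diff^1(M)$ and $0<\varepsilon<1/10$. There are a neighborhood $\cV$ of $g$ and numbers $r_0,c>0$ such that the following holds for all $f\in\cV$.
\begin{enumerate}
\item If $x$ and $f^nx$ lie in $\Gamma^i(f)$ and $r\le r_0$, then
$$\Leb(B_n(x,r))\ge c\,r^d\,e^{-\varepsilon n-S_n\psi_f(x)} .$$
\item If the orbit of $x$ meets $\Gamma^i(f)$ at arbitrarily large positive and negative times, and $d(f^nx,f^ny)\le r_0$ for all $n\in\ZZ$, then $y=x$.
\end{enumerate}
\end{Lemma}

\begin{proof}
For $f$ near $g$, the norms of $Df^{\pm1}$ and of the projections $v\mapsto v_E$ and $v\mapsto v_F$ are uniformly bounded. Let $\tau>0$ be small. Choose $\cV$ and $r_0$ so small that, for $f\in\cV$ and $x\in M$, the map $\exp_{fx}^{-1}\circ f\circ\exp_x$ agrees on $\{|v|\le r_0\}$ with a $\mathcal C^1$ map $\hat f_x:T_xM\to T_{fx}M$ satisfying $\|D\hat f_x-D_xf\|\le\tau$ everywhere. Such an extension is obtained with a bump function.

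Let $x\in\Lambda^i(f)$ and $v,w\in T_xM$. Put $u=v-w$ and $u'=\hat f_x(v)-\hat f_x(w)$, so that $|u'-D_xf(u)|\le\tau|u|$. If $\tau$ is small enough, \eqref{e.dom} gives:
\begin{enumerate}[(a)]
\item if $|u_E|\le|u_F|$, then $|u'_E|\le|u'_F|$ and $|u'_F|\ge e^{-\varepsilon}\,m(Df|_{F(x)})\,|u_F|$;
\item if $|u'_E|>|u'_F|$, then $|u_E|>|u_F|$ and $|u'_E|\le e^{\varepsilon}\,\|Df|_{E(x)}\|\,|u_E|$.
\end{enumerate}

Assume that $x,f^nx\in\Gamma^i(f)$, and let $v_{j+1}=\hat f_{f^jx}(v_j)$ for $0\le j<n$. Put $\theta=\frac34e^{\varepsilon}<1$. If $|v_{j,E}|\le|v_{j,F}|$, apply (a) with $w=0$ from time $j$ to time $n$. Otherwise apply (b) from time $j$ back to time $0$. In both cases
\begin{equation}\label{e.two-sided}
\max\big(|v_{j,E}|,|v_{j,F}|\big)\le\max\big(\theta^j|v_{0,E}|,\ \theta^{n-j}|v_{n,F}|\big).
\end{equation}
The second item follows by applying \eqref{e.two-sided} between two visits to the block, one far in the past and one far in the future.

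We turn to the first item. By (a), $\hat f_x$ sends the graph of a $1$-Lipschitz $\mathcal C^1$ map $F(x)\to E(x)$ to a graph of the same kind over $F(fx)$. The induced map $F(x)\to F(fx)$ has derivative $O(\tau)$-close to $Df|_{F(x)}$ everywhere. So it is a diffeomorphism, with Jacobian at most $e^{\varepsilon+\psi_f(x)}$.

Fix $e\in E(x)$ and start from the flat graph $e+F(x)$. We find that $v_{0,F}\mapsto v_{n,F}$ is a diffeomorphism from $F(x)$ onto $F(f^nx)$, with Jacobian at most $e^{\varepsilon n+S_n\psi_f(x)}$. By Fubini's theorem and the lower bound on the angle, the set
$$\{v_0\in T_xM:\ |v_{0,E}|\le r/3,\ |v_{n,F}|\le r/3\}$$
has volume at least a uniform constant times $r^de^{-\varepsilon n-S_n\psi_f(x)}$. On this set, \eqref{e.two-sided} gives $|v_j|\le2r/3$ for $0\le j\le n$. Hence its image by $\exp_x$ lies in $B_n(x,r)$.
\end{proof}

We say that a set $\Gamma\subset\Gamma^i(g)$ is \emph{linked} if, for all $x,y\in\Gamma$, there are $\mathcal C^1$ disks $D^u\ni x$ and $D^s\ni y$, of dimensions $i$ and $d-i$, such that:
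\begin{itemize}
\item $D^u$ and $D^s$ meet transversally;
\item the diameters of $g^{-n}D^u$ and $g^nD^s$ decay exponentially as $n\to+\infty$.
\end{itemize}
A set which is linked for $g$ is linked for every power of $g$.

\begin{Lemma}\label{Lem:linked}
Every $f\in\Diff^1(M)$ has a neighborhood $\cV$ and a number $\rho>0$ such that, for $g\in\cV$, every subset of $\Gamma^i(g)$ with diameter at most $\rho$ is linked.
\end{Lemma}

\begin{proof}
We use the maps $\hat g_x$ of the previous proof. The graph transform behind the plaque family theorem \cite[Theorem 5.5]{HPS77} gives two invariant families of $\mathcal C^1$ graphs through the origin, one over $F$ and one over $E$. Their slopes are as small as we like when $\tau$ is small.

Let $x\in\Gamma^i(g)$. By (a), the vectors of the first graph satisfy $|v_{-n,F}|\le\theta^n|v_{0,F}|$. By (b), those of the second satisfy $|v_{n,E}|\le\theta^n|v_{0,E}|$. So the parts of these graphs over the balls of radius $r_0/2$ stay, under backward and forward iteration respectively, in the region where the extensions agree with $g$. Their images by $\exp_x$ are disks $D^u$ and $D^s$ of uniform size, with the required decay, and almost tangent to $F(x)$ and $E(x)$.

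By Lemma \ref{Lem:domination} we may shrink $\cV$ and choose $\rho\ll r_0$ so that the splittings at two points within distance $\rho$ are as close as we wish. The disk $D^u$ of one point then crosses the disk $D^s$ of the other transversally.
\end{proof}

\subsection{Entropy of the short excursions}

Let $\mu$ be an ergodic measure of $f$, and let $\Gamma\subset\Gamma^i(f)$ be a compact set charged by $\mu$. An \emph{excursion} of $x$ is an interval $[a,b)$, where $a<b$ are consecutive visit times of $x$ to $\Gamma$. For $K\ge1$, let $G=G_K(f,\Gamma)$ be the set of points for which the excursion containing $0$ has length at most $K$. Note that $\mu(G_K(f,\Gamma))\to1$ as $K\to\infty$.

Let $A\subset\Gamma$ be the set where the return time $n(x)$ to $\Gamma$ is larger than $K$. Up to a null set, $M\setminus G$ is the tower over $A$ with height $n(x)$. Hence, for bounded measurable $\varphi$,
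\begin{equation}\label{e.tower}
\int_AS_{n(x)}\varphi(x)\,d\mu=\int_{M\setminus G}\varphi\,d\mu,\qquad \mu(A)\le\frac1K,\qquad\mu(G\,\triangle\,f^{-1}G)\le\frac2K .
\end{equation}
For a finite partition $\cP$, we denote by $\cP|_G$ the partition made of $M\setminus G$ and of the sets $P\cap G$, $P\in\cP$. We denote by $\partial_r\cP$ the closed $r$-neighborhood of the boundary $\partial\cP$.

\begin{Proposition}\label{Pro:local}
Let $f_k\to g$ in $\Diff^1(M)$. Let $\mu_k$ be an ergodic SRB measure of $f_k$ that charges a compact set $\Gamma_k\subset\Gamma^i(f_k)$, and assume that $\mu_k\to\mu_\infty$. Let $K_k\to\infty$ and $G_k=G_{K_k}(f_k,\Gamma_k)$. Then, for every finite partition $\cP$ with small enough diameter and $\mu_\infty(\partial\cP)=0$,
$$\liminf_{k\to\infty}\Big(h_{\mu_k}(f_k,\cP|_{G_k})-\int_{G_k}\psi_{f_k}\,d\mu_k\Big)\ge0 .$$
\end{Proposition}

\begin{proof}
We require $\diam\cP$ to be less than the radius given by Lemma \ref{Lem:balls} for $\varepsilon=1/20$. By the second item of that lemma, $\cP$ is a generator for $\mu_k$ when $k$ is large. So
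\begin{equation}\label{e.generator}
h_{\mu_k}(f_k,\cP)=h_{\mu_k}(f_k)=\int\psi_{f_k}\,d\mu_k .
\end{equation}

Now fix any $\varepsilon\in(0,1/10)$, and take $\cV,r_0,c$ from Lemma \ref{Lem:balls}. By \eqref{e.psi} and $\mu_\infty(\partial\cP)=0$, there is $r\le r_0$ such that, for all large $k$:
\begin{itemize}
\item $\mu_k(\partial_r\cP)<\varepsilon$;
\item $|\psi_{f_k}(x)-\psi_{f_k}(y)|\le\varepsilon$ whenever $x,y\in\Lambda^i(f_k)$ and $d(x,y)\le r$.
\end{itemize}
We take $k$ large, with $f_k\in\cV$ and $K_k\ge2$, and drop it from the notation.

For each $n\ge1$, choose a maximal subset $\Sigma_n$ of $\Gamma^i(f)\cap f^{-n}\Gamma^i(f)$ whose points are at mutual $d_n$-distance at least $r$. The balls $B_n(y,r/2)$, $y\in\Sigma_n$, are disjoint. By Lemma \ref{Lem:balls},
$$\sum_{y\in\Sigma_n}e^{-S_n\psi_f(y)}\le c^{-1}(2/r)^d\,e^{\varepsilon n}.$$
So there is $C\ge1$, depending only on $c,r,\varepsilon$, such that the weights
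$$w(n,y)=C^{-1}e^{-2\varepsilon n-S_n\psi_f(y)},\qquad n\ge1,\ y\in\Sigma_n,$$
have sum at most $1$.

For $x\in A$, choose measurably $y(x)\in\Sigma_{n(x)}$ with $d_{n(x)}(x,y(x))<r$. Let $\cQ$ be the countable partition made of $M\setminus A$ and of the level sets of $x\mapsto(n(x),y(x))$ in $A$.

\begin{Claim}
$\displaystyle H_\mu(\cQ)\le\int_{M\setminus G}\psi_f\,d\mu+3\varepsilon+\sfh(1/K)+\frac{\log C}K$.
\end{Claim}

\begin{proof}[Proof of the claim]
For a probability vector $(p_a)$ and positive weights $(w_a)$ with sum at most $1$, one has $-\sum p_a\log p_a\le-\sum p_a\log w_a$. We apply this to the law of $(n(x),y(x))$ conditioned on $A$, and get
\begin{align*}
H_\mu(\cQ)&\le\sfh(\mu(A))-\int_A\log w(n(x),y(x))\,d\mu\\
&\le\sfh(\mu(A))+\int_A\big(\log C+3\varepsilon\,n(x)+S_{n(x)}\psi_f(x)\big)\,d\mu .
\end{align*}
The claim follows from \eqref{e.tower}.
\end{proof}

The full itineraries of $x$ for $\cP|_G$ and for $\cQ$ allow one to guess the atom $\cP(x)$. If $x\in G$, it is given by $\cP|_G$. If $x\notin G$, then $x=f^jx'$ with $x'\in A$ and $0\le j<n(x')$. The itinerary for $\cQ$ determines $j$ and $y(x')$, and we guess $\cP(f^jy(x'))$. This guess is correct unless $x\in\partial_r\cP$.

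By Fano's inequality, the conditional entropy of $\cP$ given the two itineraries is at most $\sfh(\varepsilon)+\varepsilon\log\#\cP$. Therefore
$$h_\mu(f,\cP)\le h_\mu(f,\cP|_G)+H_\mu(\cQ)+\sfh(\varepsilon)+\varepsilon\log\#\cP .$$
Together with \eqref{e.generator} and the claim, this gives
$$h_\mu(f,\cP|_G)-\int_G\psi_f\,d\mu\ge-3\varepsilon-\sfh(\varepsilon)-\varepsilon\log\#\cP-\sfh(1/K)-\frac{\log C}K .$$
The constant $C$ does not depend on $k$. We let $k\to\infty$, and then $\varepsilon\to0$.
\end{proof}

\section{Comparison with smooth diffeomorphisms}

\subsection{Ornstein's distance}

By a \emph{process} we mean a stationary process $X=(X_n)_{n\in\ZZ}$ with values in a finite alphabet. Its entropy is denoted by $h(X)$. The distance $\bd(X,Y)$ is the infimum of the probability that $X_0\ne Y_0$, over all stationary couplings of $X$ and $Y$.

An invariant measure $\mu$ of $f$ and a finite partition $\cP$ define the process $X_n=\cP(f^nx)$, which we write $(f,\mu,\cP)$. A \emph{B-process} is a process obtained in this way from a system isomorphic to a Bernoulli shift. We use the following results of Ornstein \cite{Orn74}; see also \cite[Chapter IV]{Shi96}.

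\begin{Theorem}\label{Thm:Ornstein}
\begin{enumerate}
\item Let $W$ be a B-process, and let $Y^k$ be processes on the same alphabet. If the finite-dimensional distributions of $Y^k$ converge to those of $W$ and $h(Y^k)\to h(W)$, then $\bd(Y^k,W)\to0$.
\item A $\bd$-limit of B-processes is a B-process.
\item The system generated by a B-process is isomorphic to a Bernoulli shift.
\item If a power of a measure-preserving automorphism is isomorphic to a Bernoulli shift, then so is the automorphism.
\end{enumerate}
\end{Theorem}

The first item is often stated for ergodic $Y^k$. The general case follows by ergodic decomposition, since most components of $Y^k$ are then close to $W$ in distribution and in entropy.

\begin{Lemma}\label{Lem:distance}
Let $\cP$ be a finite partition of $M$.
\begin{enumerate}
\item $\bD((f,\mu),(g,\nu))\le\diam\cP+\bd((f,\mu,\cP),(g,\nu,\cP))$.
\item Assume that the systems $(g_j,\nu_j)$ are Bernoulli and that $\bD((f,\mu),(g_j,\nu_j))\to0$. If $\cP$ is a generator for $(f,\mu)$ and $\mu(\partial\cP)=0$, then $(f,\mu)$ is Bernoulli.
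\end{enumerate}
\end{Lemma}

\begin{proof}
A stationary coupling of the two processes lifts to an invariant coupling of $\mu$ and $\nu$: choose $x$ and $y$ independently, given their itineraries. As $\diam M=1$, this proves the first item.

For any coupling $\kappa$ with first marginal $\mu$, and any $r>0$,
$$\kappa\{\cP(x)\ne\cP(y)\}\le\mu(\partial_r\cP)+\frac1r\int d(x,y)\,d\kappa .$$
So in the second item the B-processes $(g_j,\nu_j,\cP)$ converge to $(f,\mu,\cP)$ for $\bd$. We conclude by items 2 and 3 of Theorem \ref{Thm:Ornstein}.
\end{proof}

\subsection{SRB measures on a linked set}

The next lemma is the Hopf argument, in the form used in \cite{HHTU11} and \cite{BuY23}.

\begin{Lemma}\label{Lem:Hopf}
Let $g$ be a $\mathcal C^\infty$ diffeomorphism, and let $\Gamma\subset\Gamma^i(g)$ be compact and linked.
\begin{enumerate}
\item At most one ergodic SRB measure of $g$ charges $\Gamma$.
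\item If $\nu$ is such a measure and the integers $n\ge1$ with $\nu(\Gamma\cap g^{-n}\Gamma)>0$ have greatest common divisor $1$, then $(g,\nu)$ is Bernoulli.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $\nu_1$ and $\nu_2$ be ergodic SRB measures that charge $\Gamma$. They are hyperbolic, with $i$ positive exponents. At their typical points, the disks in the definition of a linked set are open subsets of the Pesin manifolds $W^u$ and $W^s$.

The unstable conditional measures of $\nu_1$ are equivalent to the leaf volumes. So there is a $\nu_1$-typical point $x\in\Gamma$ such that almost every point of $W^u(x)$, for the leaf volume, lies in the basin of $\nu_1$.

Choose a compact set $R\subset\Gamma$ with $\nu_2(R)>0$, contained in the basin of $\nu_2$ and in a Pesin set. Choose a $\nu_2$-typical point $y\in R$ which is a density point of $R\cap W^u(y)$ in $W^u(y)$. Since $\Gamma$ is linked, $W^s(y)$ meets $W^u(x)$ transversally. By Pesin's absolute continuity theorem \cite{Pes77}, the stable manifolds of the points of $R\cap W^u(y)$ near $y$ meet $W^u(x)$ in a set of positive leaf volume. This set lies in the basin of $\nu_2$. So the two basins intersect, and $\nu_1=\nu_2$.

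For the second item, write $\nu=\frac1p\sum_{j<p}g^j_*\nu_0$ with $(g^p,\nu_0)$ Bernoulli and $p$ minimal \cite{Led84}. The measures $g^j_*\nu_0$, $0\le j<p$, are distinct ergodic SRB measures of $g^p$. By the first item applied to $g^p$, exactly one of them charges $\Gamma$, say $\nu_0$. If $\nu(\Gamma\cap g^{-n}\Gamma)>0$, then $\nu_0(g^{-n}\Gamma)>0$. So $g^n_*\nu_0$ charges $\Gamma$, and $p$ divides $n$. Hence $p=1$.
\end{proof}

\subsection{Ergodic properties of the limit measure}

\begin{Theorem}\label{Thm:comparison}
Let $g$ be a $\mathcal C^\infty$ diffeomorphism, and let $\Gamma\subset\Gamma^i(g)$ be compact and linked. Let $f_k\to g$ in $\Diff^1(M)$, and let $\Gamma_k\subset\Gamma^i(f_k)$ be compact sets whose accumulation points, as $k\to\infty$, all lie in $\Gamma$. Let $\mu_k$ be an ergodic SRB measure of $f_k$.

Assume that there are $\eta\in(0,1)$, $K\ge1$ and a set $I\subset\{1,\dots,K\}$ with greatest common divisor $1$ such that, for all $k$,
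\begin{equation}\label{e.test}
\mu_k\big(G_K(f_k,\Gamma_k)\big)\ge1-\eta\quad\text{and}\quad\mu_k(\Gamma_k\cap f_k^{-n}\Gamma_k)\ge\frac1K\ \text{ for all }n\in I .
\end{equation}
Then $g$ has a Bernoulli SRB measure $\nu$ that charges $\Gamma$, and along a subsequence
$$\limsup_{k\to\infty}\bD\big((f_k,\mu_k),(g,\nu)\big)\le\eta .$$
\end{Theorem}

\begin{proof}
\emph{Step 1: the limit of the short excursions.} After passing to a subsequence, we may assume that $\mu_k\to\mu_\infty$ and that, for every $L\ge1$, the restriction of $\mu_k$ to $G_L(f_k,\Gamma_k)$ converges to a measure $\sigma_L$. The measures $\sigma_L$ increase to a measure $\sigma\le\mu_\infty$, whose mass $\alpha$ is at least $1-\eta$. Choose $K_k\to\infty$ so slowly that, with $G_k=G_{K_k}(f_k,\Gamma_k)$,
$$\mu_k|_{G_k}\longrightarrow\sigma .$$
By \eqref{e.tower}, $\sigma$ is $g$-invariant. We put $\nu=\sigma/\alpha$.

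The set $G_L(f_k,\Gamma_k)$ lies in $\bigcup_{0\le j<L}f_k^j\Gamma_k$, so $\sigma_L$ is carried by $\bigcup_{0\le j<L}g^j\Gamma$. Hence almost every ergodic component of $\nu$ charges $\Gamma$. Ruelle's inequality for these components gives
\begin{equation}\label{e.Ruelle}
h_\nu(g)\le\int\psi_g\,d\nu .
\end{equation}

For $n\in I$, the set $\Gamma_k\cap f_k^{-n}\Gamma_k$ lies in $G_K(f_k,\Gamma_k)$. Any limit of the restrictions of $\mu_k$ to these sets is at most $\sigma_K$, has mass at least $1/K$, and is carried by $\Gamma\cap g^{-n}\Gamma$. So
\begin{equation}\label{e.returns}
\nu(\Gamma\cap g^{-n}\Gamma)>0\quad\text{for all }n\in I .
\end{equation}

\emph{Step 2: replacing the long excursions.} Let $\cP$ be a finite partition with small diameter and $\mu_\infty(\partial\cP)=0$. On $(M\times M,\mu_k\times\nu)$, consider the processes
$$X^k_n=\cP(f_k^nx),\qquad\xi^k_n=1_{G_k}(f_k^nx),\qquad W_n=\cP(g^ny).$$
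We keep $X^k$ on the short excursions, and replace it by $W$ on the long ones:
$$Y^k_n=\begin{cases}X^k_n&\text{if }\xi^k_n=1,\\ W_n&\text{if }\xi^k_n=0.\end{cases}$$
This is a stationary process, and
\begin{equation}\label{e.XY}
\bd(X^k,Y^k)\le1-\mu_k(G_k)\longrightarrow1-\alpha\le\eta .
\end{equation}

We first check that $Y^k$ converges to $W$ in distribution. Fix a word $w$ of length $L$, and let $[w]$ be the corresponding cylinder event. By \eqref{e.tower}, $\xi^k_0,\dots,\xi^k_{L-1}$ are all equal outside a set of probability at most $2L/K_k$. Since $W$ is independent of $\xi^k$,
$$\mathbb P(Y^k\in[w])=\mu_k\big(G_k\cap\{X^k\in[w]\}\big)+\big(1-\mu_k(G_k)\big)\,\mathbb P(W\in[w])+O(L/K_k).$$
Now $\mu_k|_{G_k}\to\alpha\nu$, $f_k\to g$ and $\nu(\partial\cP)=0$. So the first term tends to $\alpha\,\mathbb P(W\in[w])$, and $\mathbb P(Y^k\in[w])\to\mathbb P(W\in[w])$. By upper semicontinuity of the entropy of processes,
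\begin{equation}\label{e.upper}
\limsup_kh(Y^k)\le h(W).
\end{equation}

\emph{Step 3: no entropy is lost.} Let $Z^k$ be the process $(f_k,\mu_k,\cP|_{G_k})$. Fix $n\ge1$. The symbols $Z^k_0,\dots,Z^k_{n-1}$ determine the set $Q=\{0\le j<n:\xi^k_j=0\}$. Knowing $(Y^k_j,\xi^k_j)_{0\le j<n}$ is the same as knowing these symbols together with $(W_j)_{j\in Q}$.

For every finite set $Q\subset\ZZ$, the chain rule gives
$$H\big((W_j)_{j\in Q}\big)\ge\sum_{j\in Q}H\big(W_j\mid(W_l)_{l<j}\big)=\#Q\cdot h(W).$$
Since $W$ is independent of $Z^k$, we deduce that the pair $(Y^k,\xi^k)$ has entropy at least $h(Z^k)+(1-\mu_k(G_k))\,h(W)$.

On the other hand $\xi^k$ changes value with probability at most $2/K_k$, so $h(\xi^k)\le\sfh(2/K_k)\to0$. By \eqref{e.psi}, $\int_{G_k}\psi_{f_k}\,d\mu_k$ tends to $\alpha\int\psi_g\,d\nu$. Proposition \ref{Pro:local} then gives
\begin{equation}\label{e.lower}
\liminf_kh(Y^k)\ge\alpha\int\psi_g\,d\nu+(1-\alpha)\,h(W).
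\end{equation}
Comparing with \eqref{e.upper}, we get $h(W)\ge\int\psi_g\,d\nu$. But $h(W)\le h_\nu(g)$. By \eqref{e.Ruelle}, it follows that
\begin{equation}\label{e.equality}
h(W)=h_\nu(g)=\int\psi_g\,d\nu,\qquad\text{and then}\qquad h(Y^k)\longrightarrow h(W).
\end{equation}

\emph{Step 4: conclusion.} By \eqref{e.equality} and Ruelle's inequality, almost every ergodic component of $\nu$ is an SRB measure. These components charge $\Gamma$, so they coincide by Lemma \ref{Lem:Hopf}. Thus $\nu$ is ergodic. By \eqref{e.returns} and the same lemma, $(g,\nu)$ is Bernoulli.

So $W$ is a B-process, and $Y^k$ converges to it in distribution and in entropy. By Theorem \ref{Thm:Ornstein}, $\bd(Y^k,W)\to0$. With \eqref{e.XY} and Lemma \ref{Lem:distance}, we obtain
$$\limsup_k\bD\big((f_k,\mu_k),(g,\nu)\big)\le\diam\cP+\eta .$$
The measure $\nu$ and the subsequence do not depend on $\cP$, whose diameter can be taken arbitrarily small.
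\end{proof}

\section{Generic diffeomorphisms}

In this section we prove Theorems \ref{Thm:Bernoulli} and \ref{Thm:approx}, and the two corollaries.

\subsection{The residual set}\label{Sub:residual}

The space $\cD$ is a separable Baire space. We fix a metric on it and a countable base of open sets. We also fix a countable family of closed balls in $M$, containing finite covers of $M$ by balls of arbitrarily small radius.

A \emph{label} is a list $\omega=(\cU,N,i,B)$, where $\cU$ belongs to the base, $N\ge1$, $1\le i<d$ and $B$ is one of the balls, such that
$$\Gamma_\omega(g):=B\cap\Gamma^i(g^N)$$
is linked for $g^N$, for every $g\in\cU$. Lemma \ref{Lem:linked}, applied to $f^N$, gives the following.
\begin{itemize}
\item[$(*)$] For all $f\in\cD$, $N$ and $i$, there are finitely many labels $\omega=(\cU,N,i,B)$ with $f\in\cU$ whose sets $\Gamma_\omega(f)$ cover $\Gamma^i(f^N)$.
\end{itemize}

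A \emph{test} is a list $t=(\omega,\ell,\eta,K,I)$, where $\omega=(\cU,N,i,B)$ is a label, $\ell,K\ge1$ are integers, $\eta\in(0,1)$ is rational, and $I\subset\{1,\dots,K\}$ has greatest common divisor $1$. There are countably many tests. For $f\in\cU$, let $\cM_t(f)$ be the set of ergodic SRB measures of $f^{N\ell}$ that satisfy \eqref{e.test}, with $f^{N\ell}$ and $\Gamma_\omega(f)$ in place of $f_k$ and $\Gamma_k$.

\begin{Lemma}\label{Lem:neighborhood}
Let $t$ be a test and let $g\in\cU$ be of class $\mathcal C^\infty$. There is an open neighborhood $\cV(g,t)\subset\cU$ of $g$ with the following property. If $f\in\cV(g,t)$ and $\mu\in\cM_t(f)$, then $g^{N\ell}$ has a Bernoulli SRB measure $\nu$ that charges $\Gamma_\omega(g)$, and
$$\bD\big((f^{N\ell},\mu),(g^{N\ell},\nu)\big)\le2\eta .$$
\end{Lemma}

\begin{proof}
Otherwise there are $f_k\to g$ and $\mu_k\in\cM_t(f_k)$ for which the conclusion fails. The sets $\Gamma_\omega(f_k)$ lie in $\Gamma^i(f_k^{N\ell})$, and they accumulate only on $\Gamma_\omega(g)$, which is linked for $g^{N\ell}$. Theorem \ref{Thm:comparison}, applied to $f_k^{N\ell}\to g^{N\ell}$, gives a contradiction.
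\end{proof}

Enumerate the tests as $t_1,t_2,\dots$. For a $\mathcal C^\infty$ diffeomorphism $g\in\cD$ and $j\ge1$, let $\cV_j(g)$ be the intersection of the open ball of radius $1/j$ around $g$ with the sets $\cV(g,t_a)$, for those $a\le j$ such that the open set of $t_a$ contains $g$. Then
$$\cR=\bigcap_{j\ge1}\ \bigcup_{g}\cV_j(g)$$
is a dense $G_\delta$ subset of $\cD$.

From now on we fix $f\in\cR$, and $\mathcal C^\infty$ diffeomorphisms $g_j\in\cD$ with $f\in\cV_j(g_j)$. Then $g_j\to f$. For every test $t$ whose open set contains $f$, we have $f\in\cV(g_j,t)$ for all large $j$.

\begin{Proposition}\label{Pro:generic}
Let $\omega=(\cU,N,i,B)$ be a label with $f\in\cU$. Let $\mu'$ be an ergodic SRB measure of $f^N$ that charges $\Gamma_\omega(f)$. Then there are $\ell\ge1$ and an ergodic component $\mu_0$ of $\mu'$ for $f^{N\ell}$ such that:
\begin{enumerate}
\item for $j$ large, $g_j^{N\ell}$ has a Bernoulli SRB measure $\nu_j$ that charges $\Gamma_\omega(g_j)$, and
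$$\bD\big((f^{N\ell},\mu_0),(g_j^{N\ell},\nu_j)\big)\longrightarrow0;$$
\item $(f^{N\ell},\mu_0)$ is Bernoulli.
\end{enumerate}
\end{Proposition}

\begin{proof}
Write $T=f^N$ and $\Gamma=\Gamma_\omega(f)$. Let $\ell$ be the greatest common divisor of the integers $n\ge1$ with $\mu'(\Gamma\cap T^{-n}\Gamma)>0$, and put $\Omega=\bigcup_{n\in\ZZ}T^{\ell n}\Gamma$. Up to null sets, $\Omega,T\Omega,\dots,T^{\ell-1}\Omega$ are disjoint by the definition of $\ell$, and they cover $M$ by ergodicity. Hence $\mu_0=\ell\,\mu'|_\Omega$ is an ergodic component of $\mu'$ for $T^\ell$. It is an SRB measure of $T^\ell$.

There is a finite set $I$ with greatest common divisor $1$ such that $\mu_0(\Gamma\cap T^{-\ell n}\Gamma)>0$ for all $n\in I$. Let $\eta\in(0,1)$ be rational. For $K$ large enough, $\mu_0$ belongs to $\cM_t(f)$ with $t=(\omega,\ell,\eta,K,I)$. By Lemma \ref{Lem:neighborhood}, for $j$ large there is a Bernoulli SRB measure $\nu_j$ of $g_j^{N\ell}$ that charges $\Gamma_\omega(g_j)$ and lies at distance at most $2\eta$. By Lemma \ref{Lem:Hopf}, $\nu_j$ does not depend on $\eta$. This proves the first item.

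By Lemma \ref{Lem:balls}, every partition with small diameter is a generator for $(T^\ell,\mu_0)$. We choose one whose boundary has measure zero. The second item then follows from Lemma \ref{Lem:distance}.
\end{proof}

\subsection{Proof of Theorem \ref{Thm:Bernoulli} and of Theorem \ref{Thm:approx}(1)}

Let $\mu$ be an ergodic dominated hyperbolic SRB measure of $f\in\cR$. By Lemma \ref{Lem:power} and $(*)$, there is a label $\omega=(\cU,N,i,B)$ with $f\in\cU$ such that some ergodic component $\mu'$ of $\mu$ for $f^N$ charges $\Gamma_\omega(f)$. Take $\ell$, $\mu_0$ and $\nu_j$ from Proposition \ref{Pro:generic}, and put $q=N\ell$.

Let $p$ be the least positive integer with $f^p_*\mu_0=\mu_0$. It divides $q$, and $\mu=\frac1p\sum_{a<p}f^a_*\mu_0$. Since $(f^q,\mu_0)$ is Bernoulli, so is $(f^p,\mu_0)$, by item 4 of Theorem \ref{Thm:Ornstein}. This proves Theorem \ref{Thm:Bernoulli}.

The measure $\overline\nu_j=\frac1q\sum_{a<q}(g_j^a)_*\nu_j$ is an ergodic hyperbolic SRB measure of $g_j$. Let $\kappa_j$ be $f^q\times g_j^q$-invariant couplings of $\mu_0$ and $\nu_j$ with $\int d(x,y)\,d\kappa_j\to0$. Then $\frac1q\sum_{a<q}(f\times g_j)^a_*\kappa_j$ is an $f\times g_j$-invariant coupling of $\mu$ and $\overline\nu_j$. Since $f$ is Lipschitz and $g_j\to f$, we have $\int d(f^ax,g_j^ay)\,d\kappa_j\to0$ for each $a<q$. Hence $\bD((f,\mu),(g_j,\overline\nu_j))\to0$. \qed

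\subsection{Proof of the corollaries and of Theorem \ref{Thm:approx}(2)}

\begin{proof}[Proof of Corollary \ref{Cor:mostly}]
Let $\mu$ be the ergodic measure given by \cite[Theorem A]{BuY23}. Its exponents along $F$ are positive and its entropy is at least their sum. Its exponents along $E$ are negative. This is clear when $E$ is contracted. When $\dim E=1$, it follows from Ruelle's inequality for $f^{-1}$, since the entropy is positive. By Ruelle's inequality for $f$, the measure $\mu$ is then a dominated hyperbolic SRB measure, and Theorem \ref{Thm:Bernoulli} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor:conservative}]
The equivalence of (i) and (ii) is in \cite{ACW16}, and (iii) implies (i). Assume (i). By \cite{ACW16}, $\Leb$ is weakly mixing and dominated hyperbolic. For a generic $f\in\Diff^1_{\Leb}(M)$, the volume satisfies Pesin's entropy formula \cite{SuT12}, so it is an SRB measure. By Theorem \ref{Thm:Bernoulli} with $\cD=\Diff^1_{\Leb}(M)$, it is Bernoulli up to a period. By weak mixing it is ergodic for every power of $f$, so $\mu_0=\Leb$. Item 4 of Theorem \ref{Thm:Ornstein} gives (iii).
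\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:approx}(2)]
Fix partitions $\cP_n$ with $\Leb(\partial\cP_n)=0$ and $\diam\cP_n\to0$. The finite-dimensional distributions of $(g,\Leb,\cP_n)$ depend continuously on $g\in\Diff^1_{\Leb}(M)$. So $g\mapsto h_{\Leb}(g,\cP_n)$ is upper semicontinuous, and a generic $f$ is a continuity point of all these functions.

If moreover $f$ has positive entropy, each $(f,\Leb,\cP_n)$ is a B-process by Corollary \ref{Cor:conservative}. By Theorem \ref{Thm:Ornstein} and Lemma \ref{Lem:distance},
$$\limsup_{g\to f}\bD\big((f,\Leb),(g,\Leb)\big)\le\diam\cP_n\quad\text{for every }n .\qedhere$$
\end{proof}

\section{Finiteness}

In this last section we prove Theorem \ref{Thm:finite}. We keep $f\in\cR$ and the sequence $(g_j)$ of Subsection \ref{Sub:residual}.

\begin{Lemma}\label{Lem:unique}
Let $\omega=(\cU,N,i,B)$ be a label with $f\in\cU$. At most one ergodic SRB measure of $f^N$ charges $\Gamma_\omega(f)$.
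\end{Lemma}

\begin{proof}
Let $\mu'$ be such a measure, and take $\ell$, $\mu_0$ and $\nu_j$ from Proposition \ref{Pro:generic}. Convergence for $\bD$ implies that $\nu_j\to\mu_0$ in the weak-$*$ topology. Hence $\mu'$ is the limit of the measures
$$\frac1\ell\sum_{0\le a<\ell}(g_j^{Na})_*\nu_j .$$
Each of these is an ergodic SRB measure of $g_j^N$ that charges $\Gamma_\omega(g_j)$. By Lemma \ref{Lem:Hopf}, it is determined by $g_j$ and $\omega$. So the limit $\mu'$ is determined by $\omega$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:finite}]
An ergodic measure of $f$ is determined by any one of its ergodic components for $f^N$. By Lemma \ref{Lem:power} and $(*)$, each ergodic dominated hyperbolic SRB measure has a component that charges some $\Gamma_\omega(f)$. There are countably many labels, so Lemma \ref{Lem:unique} gives the first assertion.

Now fix $\Lambda$ and $a>0$, and put $i=\dim F$. Choose $N$ so large that $\Lambda\subset\Lambda^i(f^N)$ and $Na>\log\frac43$. Let $\mu$ satisfy the two inequalities of the theorem, and let $\mu'$ be one of its ergodic components for $f^N$. By submultiplicativity of the norm,
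$$\int\log\|Df^N|_E\|\,d\mu'\le N\int\log\|Df|_E\|\,d\mu<-Na<\log\tfrac34 ,$$
and in the same way $\int\log\|Df^{-N}|_F\|\,d\mu'<\log\frac34$. By Lemma \ref{Lem:biPliss}, $\mu'$ charges $\Gamma^i(f^N)$. By $(*)$, this block is covered by finitely many sets $\Gamma_\omega(f)$, which do not depend on $\mu$. Each of them accounts for at most one measure, by Lemma \ref{Lem:unique}.
\end{proof}

\section*{Appendix}

We recall the proof of Lemma \ref{Lem:domination}.

\begin{proof}
Let $u\in E(x)$ and $v\in F(x)$ be unit vectors. By \eqref{e.dom},
$$|D_xf(v-u)|\ge|D_xf(v)|-|D_xf(u)|\ge\tfrac12\,m(D_xf).$$
So $|v-u|\ge m(D_xf)/(2\|D_xf\|)$, which bounds the angle from below.

Iterating \eqref{e.dom} gives $m(Df^n|_{F(x)})\ge2^n\|Df^n|_{E(x)}\|$. Hence $|Df^n(v)|/\|Df^n|_{E(x)}\|$ tends to infinity for every $v\notin E(x)$. Let $E'\oplus F'$ be another splitting with the same properties. If $E'(x)\ne E(x)$, each of these two spaces contains a vector outside the other, since their dimensions are equal. Then the ratio $\|Df^n|_{E'(x)}\|/\|Df^n|_{E(x)}\|$ and its inverse both tend to infinity, which is absurd. So $E'=E$. The same argument for $f^{-1}$ gives $F'=F$.

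Finally, let $f_k\to g$ and $x_k\to x$ with $x_k\in\Lambda^i(f_k)$. Along a subsequence, the two spaces of the splitting at $x_k$ converge to subspaces of $T_xM$. These are transverse by the bound on the angle. Their iterates by $Dg$ satisfy \eqref{e.dom} by continuity, so $x\in\Lambda^i(g)$. By uniqueness, the limit does not depend on the subsequence.
\end{proof}

\begin{thebibliography}{HHTU11}

\bibitem[ABV00]{ABV00} J. F. Alves, C. Bonatti and M. Viana, SRB measures for partially hyperbolic systems whose central direction is mostly expanding, \emph{Invent. Math.} 140 (2000).

\bibitem[Avi10]{Avi10} A. Avila, On the regularization of conservative maps, \emph{Acta Math.} 205 (2010).

\bibitem[AvB12]{AvB12} A. Avila and J. Bochi, Nonuniform hyperbolicity, global dominated splittings and generic properties of volume-preserving diffeomorphisms, \emph{Trans. Amer. Math. Soc.} 364 (2012).

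\bibitem[ACW16]{ACW16} A. Avila, S. Crovisier and A. Wilkinson, Diffeomorphisms with positive metric entropy, \emph{Publ. Math. IH\'ES} 124 (2016). The numbering refers to arXiv:1408.4252.

\bibitem[BoR75]{BoR75} R. Bowen and D. Ruelle, The ergodic theory of Axiom A flows, \emph{Invent. Math.} 29 (1975).

\bibitem[Bur24]{Bur24} D. Burguet, SRB measures for $C^\infty$ surface diffeomorphisms, \emph{Invent. Math.} 235 (2024).

\bibitem[BuY23]{BuY23} D. Burguet and D. Yang, SRB measures for mostly expanding partially hyperbolic diffeomorphisms via the variational approach, arXiv preprint (2023).

\bibitem[CaQ01]{CaQ01} J. Campbell and A. Quas, A generic $C^1$ expanding map has a singular S-R-B measure, \emph{Comm. Math. Phys.} 221 (2001).

\bibitem[CoQ98]{CoQ98} Z. Coelho and A. Quas, Criteria for $\overline d$-continuity, \emph{Trans. Amer. Math. Soc.} 350 (1998).

\bibitem[CYZ20]{CYZ20} S. Crovisier, D. Yang and J. Zhang, Empirical measures of partially hyperbolic attractors, \emph{Comm. Math. Phys.} 375 (2020).

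\bibitem[DGT26]{DGT26} N. Ding, S. Gan and Y. Tong, SRB measures for $C^{1+\mathrm{Dini}}$ diffeomorphisms, arXiv:2607.13530.

\bibitem[HPS77]{HPS77} M. Hirsch, C. Pugh and M. Shub, \emph{Invariant manifolds}, Lecture Notes in Math. 583, Springer, 1977.

\bibitem[Led84]{Led84} F. Ledrappier, Propri\'et\'es ergodiques des mesures de Sina\"\i, \emph{Publ. Math. IH\'ES} 59 (1984).

\bibitem[LeY85]{LeY85} F. Ledrappier and L.-S. Young, The metric entropy of diffeomorphisms I, \emph{Ann. of Math.} 122 (1985).

\bibitem[Orn74]{Orn74} D. Ornstein, \emph{Ergodic theory, randomness, and dynamical systems}, Yale University Press, 1974.

\bibitem[OrW91]{OrW91} D. Ornstein and B. Weiss, Statistical properties of chaotic systems, \emph{Bull. Amer. Math. Soc.} 24 (1991).

\bibitem[Pes77]{Pes77} Ya. Pesin, Characteristic Lyapunov exponents and smooth ergodic theory, \emph{Russian Math. Surveys} 32 (1977).

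\bibitem[Qiu11]{Qiu11} H. Qiu, Existence and uniqueness of SRB measure on $C^1$ generic hyperbolic attractors, \emph{Comm. Math. Phys.} 302 (2011).

\bibitem[Qua96]{Qua96} A. Quas, Non-ergodicity for $C^1$ expanding maps and $g$-measures, \emph{Ergodic Theory Dynam. Systems} 16 (1996).

\bibitem[RoY80]{RoY80} C. Robinson and L.-S. Young, Nonabsolutely continuous foliations for an Anosov diffeomorphism, \emph{Invent. Math.} 61 (1980).

\bibitem[HHTU11]{HHTU11} F. Rodriguez Hertz, M. A. Rodriguez Hertz, A. Tahzibi and R. Ures, Uniqueness of SRB measures for transitive diffeomorphisms on surfaces, \emph{Comm. Math. Phys.} 306 (2011).

\bibitem[Rue76]{Rue76} D. Ruelle, A measure associated with Axiom A attractors, \emph{Amer. J. Math.} 98 (1976).

\bibitem[Rue78]{Rue78} D. Ruelle, An inequality for the entropy of differentiable maps, \emph{Bol. Soc. Brasil. Mat.} 9 (1978).

\bibitem[Shi96]{Shi96} P. Shields, \emph{The ergodic theory of discrete sample paths}, Graduate Studies in Mathematics 13, Amer. Math. Soc., 1996.

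\bibitem[Sin72]{Sin72} Ya. Sinai, Gibbs measures in ergodic theory, \emph{Russian Math. Surveys} 27 (1972).

\bibitem[SuT12]{SuT12} W. Sun and X. Tian, Dominated splitting and Pesin's entropy formula, \emph{Discrete Contin. Dyn. Syst.} 32 (2012).

\bibitem[Yan19]{Yan19} J. Yang, Geometrical and measure-theoretic structures of maps with mostly expanding center, arXiv:1904.10880.

\end{thebibliography}

\end{document}
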